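\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathbb{F}}
\newcommand{\ax}{\mathcal{A}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Op}{\mathcal{O}_{\mathfrak p}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\bs}{\backslash}

\title[Green's functions on hyperbolic 3-manifolds]{Algebraicity of higher Green's functions at closed geodesics of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

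\begin{document}

\begin{abstract}
We prove an analogue, on hyperbolic 3-space, of the Gross--Zagier algebraicity conjecture for individual values of higher Green's functions. The role of CM points is played by closed geodesics. For every lattice in $\PSL_2(\C)$, arithmetic or not, and throughout the range of absolute convergence, the value at two distinct geodesics is an algebraic multiple of $\pi$. The value on the diagonal differs from the complex length by such a number. We also prove the corresponding statements when one or both geodesics are replaced by cusps, which extend classical results on quotients of Hecke $L$-values to non-arithmetic lattices. For closed manifolds we identify the denominators, at good primes, with the torsion in a twisted homology group.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The values of automorphic Green's functions at CM points have been studied by many authors since the work of Gross and Zagier \cite{GZ}. Let $q_1,q_2$ be inequivalent primitive positive definite integral binary quadratic forms of discriminants $\Delta_1,\Delta_2$, and let $[\cdot,\cdot]$ be the bilinear form which polarizes the discriminant. At the corresponding pair of points, the $k$-th Green's function of the modular curve has the value
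\begin{equation}\label{classical}
-2\sum_{\gamma\in\PSL_2(\Z)}Q_{k-1}\left(\frac{|[\gamma q_1,q_2]|}{\sqrt{\Delta_1\Delta_2}}\right),
\end{equation}
where $Q_{k-1}$ is the Legendre function of the second kind. Gross and Zagier conjectured that, in the absence of cusp forms of weight $2k$, this is $(\Delta_1\Delta_2)^{(1-k)/2}$ times the logarithm of an algebraic number. A version averaged over all classes of forms was proved in \cite{GKZ}. The conjecture for individual values was proved much later, by Li \cite{Li} and Bruinier, Li and Yang \cite{BLY}.

The problem of finding an analogue on hyperbolic 3-space $\HH^3$, where complex multiplication is not available, was taken up by Herrero, Imamo\=glu, von Pippich and Schwagenscheidt \cite{HIPS}. They work with Bianchi groups and with the points of $\HH^3$ defined by positive Hermitian forms. They obtain algebraicity theorems for double averages, and they give evidence that the statement for individual values may fail. In this paper we show that there is a theorem for individual values if one keeps the series \eqref{classical} as it stands and lets the quadratic forms have complex coefficients. The CM points then become closed geodesics. No average is taken and no hypothesis on cusp forms is made. The lattice need not even be arithmetic.

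Let us fix the notation for the precise statements. Let $\Gamma\subset\PSL_2(\C)$ be a lattice. After a conjugation, $\Gamma$ lies in $\PSL_2(F)$ for a number field $F\subset\C$, see \cite[Chapter 3]{MR}. We enlarge $F$ so that it is stable under complex conjugation. We write binary quadratic forms as polynomials $q=AX^2+BX+C$ and put
\[
[q_1,q_2]:=B_1B_2-2A_1C_2-2A_2C_1,\qquad \Delta(q):=[q,q].
\]
A non-zero form $q$ with coefficients in $F$ will be called \emph{special} if its stabilizer $\Gamma_q$ is infinite. A special form is \emph{hyperbolic} if $\Delta(q)\neq0$ and \emph{parabolic} otherwise. In the first case the geodesic joining the roots of $q$ is closed in $\Gamma\bs\HH^3$, and in the second case the root of $q$ is a cusp. All closed geodesics and all cusps arise in this way. For a Bianchi group with field $F$, the hyperbolic forms are those whose discriminant is not a square in $F$.

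We fix integers $k,l$ with
\[
l\geq0,\qquad k\geq l+3.
\]
Let $P_l$ be the Legendre polynomial. For $t\in\C\setminus[-1,1]$ one has
\begin{equation}\label{defQ}
Q_{k-1}(t)=2^{-k}\int_{-1}^1\frac{(1-u^2)^{k-1}}{(t-u)^k}\,du,
\end{equation}
and for $t\in(-1,1)$ we let $Q_{k-1}(t)$ be the mean of the two boundary values. For special forms $q_1,q_2$ let $S(q_1,q_2)$ be the set of $\Gamma_{q_2}$-orbits of those forms $q\in\Gamma q_1$ which are not multiples of $q_2$. If both forms are hyperbolic, we choose square roots $\delta_i$ of $\Delta(q_i)$, put $R:=\delta_1\delta_2$ and define
\begin{equation}\label{defG}
G_{k,l}(q_1,q_2):=-2\sum_{q\in S(q_1,q_2)}Q_{k-1}(t_q)\,\overline{P_l(t_q)},\qquad t_q:=\frac{[q,q_2]}{R}.
\end{equation}
The numbers $t_q$ are the hyperbolic cosines of the complex lengths of the common perpendiculars of the two closed geodesics. For $l=0$ this is the series \eqref{classical}. Our main result is the following.

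\begin{thm}\label{thmA}
Let $q_1,q_2$ be hyperbolic forms. Then \eqref{defG} converges absolutely.
\begin{itemize}
\item[(i)] If $\Gamma q_1$ contains no multiple of $q_2$, then
\[
R^{k-1}\,\overline{R}^{\,l}\,G_{k,l}(q_1,q_2)\in\pi iF.
\]
\item[(ii)] If $\Gamma$ is torsion-free, $q_1=q_2$ and $\delta_1=\delta_2$, then
\[
G_{k,l}(q_1,q_1)\in\lambda+\pi iF,
\]
where $\lambda$ is the complex length of a generator of $\Gamma_{q_1}$.
\end{itemize}
\end{thm}

The number $\lambda$ is a logarithm of an algebraic number and has positive real part. By Baker's theorem the value in (ii) is therefore transcendental, and in particular it is never zero.

If one of the two forms is parabolic, the Legendre functions degenerate to powers, and we consider
\begin{equation}\label{defZ}
Z_{k,l}(q_1,q_2):=\sum_{q\in S(q_1,q_2)}\frac{\overline{[q,q_2]}^{\,l}}{[q,q_2]^k}.
\end{equation}

\begin{thm}\label{thmB}
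Let $q_1$ be parabolic and let $q_2$ be special. Then \eqref{defZ} converges absolutely.
\begin{itemize}
\item[(i)] If $q_2$ is hyperbolic, then $\delta_2Z_{k,l}(q_1,q_2)\in F$.
\item[(ii)] If $q_2$ is parabolic, then $\pi i\,Z_{k,l}(q_1,q_2)\in F$.
\end{itemize}
\end{thm}

Suppose for example that $\infty$ is a cusp, with group of translations $\Lambda\subset\Gamma$, and let $(a,c)$ denote the first column of an element of $\Gamma$. Regard the hyperbolic form $q_2$ as a homogeneous polynomial. Then the theorem says that
\[
\sum_{\Gamma_{q_2}\bs\Gamma/\Lambda}\frac{\overline{q_2(a,c)}^{\,l}}{q_2(a,c)^k}
\qquad\text{and}\qquad
\pi\sum_{\Lambda\bs\Gamma/\Lambda,\ c\neq0}\frac{\bar c^{\,2l}}{c^{2k}}
\]
are algebraic. For congruence subgroups of Bianchi groups these sums are expressed by quotients of Hecke $L$-values, whose algebraicity is known from the work of Damerell \cite{Da}, Harder \cite{Ha1}, \cite{Ha2} and Colmez \cite{Co}. Theorem \ref{thmB} applies equally to the group of any hyperbolic knot.

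Our last result concerns the denominators in Theorem \ref{thmA}. Let $\Gamma$ be torsion-free and let $q_1,q_2$ be hyperbolic. Since an isometry which reverses a geodesic has order two, the orbit $\Gamma q_1$ contains at most one multiple $q$ of $q_2$. We put $\varepsilon:=t_q^{k+l}\in\{\pm1\}$ if there is one, and $\varepsilon:=0$ otherwise. With $\lambda$ the complex length of a generator of $\Gamma_{q_2}$, let
\begin{equation}\label{deflk}
\lk(q_1,q_2):=\frac{R^{k-1}\,\overline{R}^{\,l}}{2\pi i}\bigl(\varepsilon\lambda-G_{k,l}(q_1,q_2)\bigr).
\end{equation}
Any determination of $\lambda$ modulo $2\pi i$ may be used. We shall see that $\lk(q_1,q_2)\in F$ in all cases. For a prime $\pp$ of $F$ let $\Op\subset F$ be the local ring and $\kk$ the residue field. Let $V_{m}(\Op)$ denote the module of polynomials of degree at most $m$ over $\Op$, and define $V_m(\kk)$ in the same way. A hyperbolic form $q$ over $\Op$, with a choice of $\sqrt{\Delta(q)}$, determines an oriented closed geodesic. Together with the coefficient $q^{k-1}$ this geodesic defines a class $z_q\in H_1(\Gamma,V_{2k-2}(\Op))$.

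\begin{thm}\label{thmC}
Let $\Gamma$ be torsion-free and cocompact and let $l=0$. Let $\pp$ be a prime of residue characteristic $p>2k+1$ such that $\Gamma\subset\PSL_2(\Op)$ and such that $\Gamma$ acts irreducibly on $V_{2k-2}(\kk)$. Then the finite $\Op$-module $H:=H_1(\Gamma,V_{2k-2}(\Op))$ is generated by the classes $z_q$, and
\[
(z_{q_1},z_{q_2})\mapsto\lk(q_1,q_2)
\]
defines a perfect pairing $H\times H\to F/\Op$. In particular, the least power of $\pp$ which clears the denominators of all the $\lk(q_1,q_2)$, for $q_1,q_2$ hyperbolic over $\Op$, is the annihilator of $H$.
\end{thm}

For given $\Gamma$ and $k$ the hypotheses exclude only finitely many primes. For arithmetic lattices, twisted torsion groups of this kind are exponentially large in the volume \cite{BV} and in $k^2$ \cite{MM}.

We now describe the proof. For a Fuchsian group, periods of the series $\sum q(z)^{-k}$ along closed geodesics were studied by Katok \cite{Ka} and by Kohnen and Zagier \cite{KZ}. For $k=2$ the expression $\lambda+2\sum Q_1(t_q)$ occurs in Riera's formula for the Weil--Petersson product \cite{Ri}. A lattice in $\PSL_2(\C)$ has no domain of discontinuity on the sphere, so that this series does not define a function in our situation. We therefore pull back each differential $(X-z)^{2k-2}q(z)^{-k}dz$ to $\HH^3$ by its own map, namely the normal projection from the axis of $q$ to the sphere at infinity. The resulting closed forms can be summed, and their periods along another axis are still given by the integral \eqref{defQ}. The sum has algebraic residues along the axes. Since the coefficient system has no interior cohomology, the residues and the behaviour at the cusps determine all the periods.

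Several ingredients of this argument have a history. Poincar\'e series of differential forms attached to geodesics go back to Kudla and Millson \cite{KM}. The vanishing of the interior cohomology is due to Raghunathan \cite{Ra} and Borel and Wallach \cite{BW}; see \cite{MFP} for manifolds with cusps. Rationality of Eisenstein classes as a source of algebraicity theorems is Harder's method. Pfaff and Raimbault \cite[Section 4]{PR} observed for subgroups of Bianchi groups that rationality of the constant term follows directly from the absence of interior cohomology, and we use this observation for Theorem \ref{thmB} (ii). Linking numbers with trivial coefficients are related to Poincar\'e series on surfaces in \cite{DR}, and to modular forms, for arithmetic 3-manifolds, in \cite{Ch}.

We point out two limits of our results. They concern the series \eqref{defG}, and they do not decide the question of \cite{HIPS} about the resolvent kernel at special points of $\HH^3$. Also, we do not treat the case $k-l\leq2$, in which the series would have to be regularized.

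\medskip

The differential forms are constructed and estimated in section \ref{secforms}. In section \ref{seccoh} we prove that their sums have rational periods. These periods are computed in section \ref{secperiods}, which ends with the proofs of Theorems \ref{thmA} and \ref{thmB}. Section \ref{sectors} contains the proof of Theorem \ref{thmC}.

\section{The differential forms attached to a quadratic form}\label{secforms}

Let $G:=\PSL_2(\C)$. We write the points of $\HH^3$ as $x=(z,y)$ with $z\in\C$ and $y>0$, and we put $o:=(0,1)$. For even $n\geq0$ let $V_n$ be the space of complex polynomials in $X$ of degree at most $n$. An element $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ acts on it by $(g^{-1}f)(X)=(cX+d)^nf(gX)$. One has
\begin{equation}\label{action}
g\cdot(X-z)^n=(cz+d)^n(X-gz)^n,\qquad (gf)(gz)=(cz+d)^{-n}f(z).
\end{equation}
Define a symmetric bilinear form on $V_n$ by $\langle X^r,X^s\rangle:=(-1)^r\binom nr^{-1}$ for $r+s=n$, and by $\langle X^r,X^s\rangle:=0$ otherwise. It satisfies
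\begin{equation}\label{reproduce}
\langle f,(X-z)^n\rangle=f(z),
\end{equation}
and so it is $G$-invariant by \eqref{action}. If $q_1,q_2\in V_2$ and $R^2=\Delta(q_1)\Delta(q_2)$, then
\begin{equation}\label{legendre}
\langle q_1^l,q_2^l\rangle=c_l\,R^lP_l\bigl([q_1,q_2]/R\bigr),\qquad c_l:=(-1)^l\tbinom{2l}{l}^{-1}.
\end{equation}
Indeed, both sides are invariant polynomials in $(q_1,q_2)$, so we may assume that $q_2=\delta_2X$. The identity then says that the coefficient of $X^l$ in $q_1^l$ is $\delta_1^lP_l(B_1/\delta_1)$, which is Laplace's formula. For $R=0$ the right-hand side of \eqref{legendre} is to be read as $(-[q_1,q_2]/2)^l$.

We also need the norms
\[
|f|_{(z,y)}^2:=\sum_{r=0}^n\binom nr^{-1}\left|\frac{f^{(r)}(z)}{r!}\right|^2y^{2r-n}.
\]
The norm $|\cdot|_o$ is the standard $\operatorname{SU}(2)$-invariant one. One has $|gf|_{gx}=|f|_x$ and $|\langle f,h\rangle|\leq|f|_x|h|_x$. For $q=AX^2+BX+C$ the definition reads
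\begin{equation}\label{normq}
y^2|q|^2_{(z,y)}=|A|^2y^4+\tfrac12|2Az+B|^2y^2+|q(z)|^2.
\end{equation}

From now on we put $m:=2k-2$ and
\[
V:=V_m\otimes\overline{V_{2l}},
\]
where the bar denotes the complex conjugate representation. We equip $V$ with the product norms and with the complex bilinear form $\langle f\otimes\bar h,f_1\otimes\bar h_1\rangle:=\langle f,f_1\rangle\overline{\langle h,h_1\rangle}$. The $F$-span $V(F)$ of the monomials is stable under $\PSL_2(F)$. For $q\in V_2$ let $v_q:=q^{k-1}\otimes\overline{q^l}$. This vector is fixed by the stabilizer of $q$.

Every non-zero $q\in V_2$ is equivalent under $G$ either to the constant $1$ or to $\delta X$, where $\delta$ is a prescribed square root of $\Delta(q)\neq0$. In the second case let $\ax_q$ be the geodesic joining the roots of $q$. We orient it by requiring that $\ax_{\delta X}$ run from $0$ to $\infty$. By \eqref{action} the derivative of $q$ at a finite root is invariant under $G$. Thus it equals $\delta$ at the initial point and $-\delta$ at the end point. In the first case we put $\ax_q:=\emptyset$. From \eqref{normq} we get
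\begin{equation}\label{normdist}
|1|_{(z,y)}=y^{-1},\qquad |q|_x^2=\tfrac12|\Delta(q)|\cosh\bigl(2\operatorname{dist}(x,\ax_q)\bigr)\quad\text{if }\Delta(q)\neq0.
\end{equation}
Hence the gradient of $x\mapsto|q|^2_x$ vanishes exactly on $\ax_q$. For $x\notin\ax_q$ let $\pi_q(x)\in\PP^1(\C)$ be the end point of the geodesic ray which leaves $x$ in the direction of this gradient. It depends smoothly on the pair $(q,x)$. Moreover $\pi_{gq}(gx)=g\pi_q(x)$, and $\pi_{\mu q}=\pi_q$ for $\mu\in\C^*$. Explicitly,
\begin{equation}\label{projections}
\pi_1(z,y)=z,\qquad\pi_X(z,y)=\sqrt{|z|^2+y^2}\,\frac z{|z|},\qquad\pi_{X^2}(z,y)=z+\frac{y^2}{\bar z}.
\end{equation}
In particular, $\pi_q$ takes its values in the complement of the roots of $q$ in $\PP^1(\C)$, and it extends continuously to this complement as the identity.

By \eqref{action}, the $V$-valued meromorphic differential
\[
\Phi_q:=\frac{(X-z)^m\otimes\overline{q^l}}{q(z)^k}\,dz
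\]
satisfies $g^*\Phi_{gq}=g\cdot\Phi_q$. Here $\overline{q^l}$ is a constant vector of $\overline{V_{2l}}$. It follows that the only poles of $\Phi_q$ on $\PP^1(\C)$ are the roots of $q$. We define
\[
\omega_q:=\pi_q^*\Phi_q.
\]
This is a smooth closed $V$-valued $1$-form on $\HH^3\setminus\ax_q$, and
\begin{equation}\label{equivariance}
g^*\omega_{gq}=g\cdot\omega_q,\qquad\omega_{\mu q}=\mu^{-k}\bar\mu^l\omega_q.
\end{equation}

\begin{lem}\label{lemomega}
\begin{itemize}
\item[(i)] There is a constant $C_0$, depending only on $k$ and $l$, such that $|\omega_q|_x\leq C_0|q|_x^{l-k}$ whenever $|q|_x^2\geq|\Delta(q)|$.
\item[(ii)] Let $\Delta(q)=\delta^2\neq0$, and let $\sigma$ be a loop in $\HH^3\setminus\ax_q$ with winding number $n$ around the oriented axis. Then
\[
\frac{\delta^{2k-1}}{2\pi i}\int_\sigma\omega_q=n\,(-1)^{k-1}\binom m{k-1}v_q.
\]
\end{itemize}
\end{lem}

\begin{proof}
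For (i) we may assume by \eqref{equivariance} that $x=o$ and $|q|_o=1$. The forms with $|q|_o=1$ and $|\Delta(q)|\leq1$ make up a compact set. By \eqref{normdist} none of their axes passes through $o$. The bound follows by continuity.

For (ii) we may assume that $q=\delta X$. Then $\pi_q\circ\sigma$ winds $n$ times around $0$. The residue of $(X-z)^m(\delta z)^{-k}dz$ at $0$ is
\[
(-1)^{k-1}\binom m{k-1}\delta^{-k}X^{k-1}=(-1)^{k-1}\binom m{k-1}\delta^{1-2k}q^{k-1}.\qedhere
\]
\end{proof}

Until the end of section \ref{secperiods} we assume that $\Gamma$ is torsion-free.

\begin{lem}\label{lemconv}
Let $q_1$ be special. Then $\sum_{q\in\Gamma q_1}|q|_x^{l-k}$ converges locally uniformly on $\HH^3$. The axes $\ax_q$, $q\in\Gamma q_1$, form a locally finite family. On their complement $U$ the series $\sum_{q\in\Gamma q_1}\omega_q$ converges absolutely and locally uniformly, together with all its derivatives.
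\end{lem}

\begin{proof}
Write $q=\gamma q_1$, so that $|q|_o=|q_1|_{\gamma^{-1}o}$. We are free to multiply $\gamma$ on the right by $\Gamma_{q_1}$. If $q_1$ is hyperbolic, we can thus arrange that the projection of $\gamma^{-1}o$ to $\ax_{q_1}$ lies in a fixed compact set. If $q_1$ is parabolic, we may assume that it is constant, and we can arrange that $\gamma^{-1}o=(z,y)$ with $z$ bounded. Here $y$ is bounded above, because $\infty$ is a cusp. In both cases \eqref{normdist} gives $|q|_o\gg e^{\operatorname{dist}(o,\gamma o)}$. The number of $\gamma\in\Gamma$ with $\operatorname{dist}(o,\gamma o)\leq r$ is $O(e^{2r})$, and $k-l>2$. This proves convergence at $o$. The norms $|\cdot|_x$ are uniformly equivalent for $x$ in a compact set $\Omega$, so the first assertion follows.

As $q$ runs through $\Gamma q_1$, the discriminant of $q/|q|_o$ tends to zero. By \eqref{normdist}, all but finitely many of the forms $q/|q|_o$ therefore lie in a compact set of non-zero forms whose axes avoid $\Omega$. For these $q$, every derivative of $\omega_q$ is $O(|q|_o^{l-k})$ on $\Omega$ by \eqref{equivariance}. This proves the other assertions.
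\end{proof}

The set $U$ is open, connected and $\Gamma$-invariant. If $q_1$ is parabolic, it is all of $\HH^3$. We put
\begin{equation}\label{defTheta}
\Theta_{q_1}:=\nu\sum_{q\in\Gamma q_1}\omega_q,\qquad
\nu:=\begin{cases}\delta_1^{2k-1}/2\pi i&\text{if $q_1$ is hyperbolic},\\1&\text{if $q_1$ is parabolic}.\end{cases}
\end{equation}
This is a closed form on $U$ with $\gamma^*\Theta_{q_1}=\gamma\cdot\Theta_{q_1}$ for $\gamma\in\Gamma$. In the hyperbolic case we orient all the axes by means of $\delta_1$. For a loop $\sigma$ in $U$, Lemma \ref{lemomega} then gives
\begin{equation}\label{loops}
\int_\sigma\Theta_{q_1}=(-1)^{k-1}\binom m{k-1}\sum_{q\in\Gamma q_1}n_q(\sigma)\,v_q\in V(F),
\end{equation}
where $n_q(\sigma)$ is the winding number around $\ax_q$. The sum is finite, since a ball containing $\sigma$ meets only finitely many axes. In the parabolic case all integrals over loops vanish.

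\section{Cohomology and the rationality of periods}\label{seccoh}

Let $M:=\Gamma\bs\HH^3$, and let $\kappa\geq0$ be its number of cusps. We identify $H^*(\Gamma,V)$ with the de Rham cohomology of $M$ with coefficients in the flat bundle defined by $V$. The next lemma is well known, see \cite{Ra}, \cite{BW}, \cite{MFP}. We include the argument because we need it for all lattices and for $l>0$.

\begin{lem}\label{lemvanish}
One has $\dim H^1(\Gamma,V)\leq\kappa$.
\end{lem}

\begin{proof}
Let $\mathfrak g$ be the real Lie algebra of $G$, and let $K$ be the stabilizer of $o$. Let $\mathcal H$ be the $(\mathfrak g,K)$-module of smooth $K$-finite vectors in $L^2(\Gamma\bs G)$. Let $\mathcal C',\mathcal C''$ be the Casimir elements of the two simple factors of $\mathfrak g\otimes\C$, normalized so as to act on $V$ by $m(m+2)$ and $2l(2l+2)$. On a unitary representation they are formally adjoint to each other. Thus the central element $D:=\mathcal C'-\mathcal C''$ is skew-symmetric, and hence essentially skew-adjoint on the smooth vectors \cite{NS}. On $V\cong V^*$ it acts by a real number $s$, and $s\neq0$ because $m>2l$. The resolvent of $D$ at $s$ is bounded and commutes with $G$. Therefore $D-s$ is an automorphism of $\mathcal H$. By Wigner's lemma \cite[I.4]{BW} it induces zero on $H^*(\mathfrak g,K;\mathcal H\otimes V)$, so that this cohomology vanishes.

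In particular, every compactly supported closed $V$-valued $1$-form on $M$ is exact. This means that the restriction
\[
H^1(\Gamma,V)\to\bigoplus_{i=1}^\kappa H^1(T_i,V)
\]
to the cusp tori is injective. By Stokes' theorem its image is isotropic for the cup product, which is non-degenerate. The space $H^0(T_i,V)$ is the line fixed by a maximal unipotent subgroup of $G$, and $H^2(T_i,V)$ is dual to it. Since the Euler characteristic is zero, $H^1(T_i,V)$ has dimension two. The lemma follows.
\end{proof}

We now attach a linear functional to each cusp. The cusp lies in $\PP^1(F)$, and we move it to $\infty$ by a fixed element of $\PSL_2(F)$. Its stabilizer becomes a lattice $\Lambda\subset F$ of translations. Let $T_y:=\Lambda\bs(\C\times\{y\})$. The two forms
\begin{equation}\label{torusforms}
\omega_1=\bigl((X-z)^m\otimes\bar1\bigr)\,dz,\qquad\eta:=\bigl(1\otimes\overline{(X-z)^{2l}}\bigr)\,d\bar z
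\end{equation}
are closed and $\Lambda$-equivariant. Their integrals from $0$ to any point of $\Lambda$ lie in $V(F)$. Hence their classes belong to $H^1(\Lambda,V(F))$. For an $F$-vector space $E$ let
\[
\psi:H^1(\Gamma,V(F)\otimes_FE)\to E
\]
be the map which restricts a class to $\Lambda$, takes the cup product with $[\eta]$ and evaluates on the torus. It is natural in $E$. For $E=\C$ it is given on closed forms by
\begin{equation}\label{defpsi}
\psi(\alpha)=\int_{T_y}\langle\alpha\wedge\eta\rangle.
\end{equation}
The right-hand side makes sense for any closed equivariant form defined for large $y$, and it does not depend on $y$.

\begin{lem}\label{lemcusp}
Let $q_1$ be special. If $q_1$ is parabolic and its root represents the given cusp, then $\psi(\Theta_{q_1})\in F^*$. In all other cases $\psi(\Theta_{q_1})=0$.
\end{lem}

\begin{proof}
If $q_1$ is hyperbolic, its geodesic is compact in $M$. So in every case there is a $y_0$ such that $\Theta_{q_1}$ is defined for $y\geq y_0$, and such that Lemma \ref{lemomega} (i) applies there to all $q\in\Gamma q_1$. The norm of $\eta$ is a constant times $y^{l-k+2}$, and the area form of $T_y$ is $y^{-2}$ times the Euclidean one. Hence, if $\mathcal F$ is a fundamental parallelogram for $\Lambda$, the total contribution of the non-constant forms $q\in\Gamma q_1$ to \eqref{defpsi} is at most a constant times
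\[
\int_{\mathcal F}\ \sum_{q\text{ non-constant}}\bigl(y\,|q|_{(z,y)}\bigr)^{l-k}\,|dz\wedge d\bar z|.
\]
This is finite by Lemma \ref{lemconv}. By \eqref{normq} each term decreases to zero as $y\to\infty$, so the whole expression tends to zero.

The orbit $\Gamma q_1$ contains a constant form only in the first case of the lemma. It then contains exactly one, say $\mu\in F^*$. By \eqref{equivariance} and \eqref{reproduce} its contribution is
\[
\mu^{-k}\bar\mu^l\int_{\mathcal F}dz\wedge d\bar z=\mu^{-k}\bar\mu^l\,(w_1\bar w_2-w_2\bar w_1)\in F^*,
\]
where $w_1,w_2$ is an oriented basis of $\Lambda$.
\end{proof}

\begin{prop}\label{proprational}
Let $q_1$ be special and let $x_0\in U$. There is a vector $u\in V$ such that
\[
\int_{x_0}^{\gamma x_0}\Theta_{q_1}\in\gamma u-u+V(F)
\]
for all $\gamma\in\Gamma$ and all paths in $U$ from $x_0$ to $\gamma x_0$. In particular, if $v\in V(F)$ is fixed by $\gamma$, then
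\[
\int_{x_0}^{\gamma x_0}\langle\Theta_{q_1},v\rangle\in F.
\]
\end{prop}

\begin{proof}
The functionals of the $\kappa$ cusps together define maps
\[
\Psi_E:H^1(\Gamma,V(F)\otimes_FE)\to E^\kappa.
\]
Applying Lemma \ref{lemcusp} to one parabolic form for each cusp, we see that $\Psi_\C$ is onto. By Lemma \ref{lemvanish} it is bijective. Since $\Gamma$ is finitely presented, one has $\Psi_E=\Psi_F\otimes_FE$. Hence $\Psi_E$ is bijective for every $E$.

We take $E=\C/F$, so that $V(F)\otimes_FE=V/V(F)$. By \eqref{loops},
\[
\theta(\gamma):=\int_{x_0}^{\gamma x_0}\Theta_{q_1}\ \bmod V(F)
\]
does not depend on the path. By the equivariance of $\Theta_{q_1}$ it is a cocycle, whose class does not depend on $x_0$. To compute $\psi(\theta)$ for a given cusp, we may take $x_0$ in a horoball at this cusp which is contained in $U$. The restriction of $\theta$ to $\Lambda$ is then the reduction of the $V$-valued cocycle defined by $\Theta_{q_1}$ on the horoball. Thus $\psi(\theta)$ is the image of $\psi(\Theta_{q_1})$ in $\C/F$, which is zero by Lemma \ref{lemcusp}. Therefore $\theta$ is a coboundary. This is the first assertion. The second follows because $\langle\gamma u-u,v\rangle=0$.
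\end{proof}

\section{Computation of the periods}\label{secperiods}

\subsection{Periods along a closed geodesic}

Let $q_1$ be special and let $q_2$ be hyperbolic. Let $\alpha$ be the initial point and $\beta$ the end point of $\ax_{q_2}$. In a discrete group, an element of infinite order which shares a fixed point with a loxodromic element shares both. Therefore a form $q\in\Gamma q_1$ which is not a multiple of $q_2$ vanishes neither at $\alpha$ nor at $\beta$. By \eqref{reproduce} we have
\begin{equation}\label{scalarform}
\langle\Phi_q,v_{q_2}\rangle=\overline{\langle q^l,q_2^l\rangle}\ \frac{q_2(z)^{k-1}}{q(z)^k}\,dz.
\end{equation}
For such a form $q$ we define
\[
J(q):=\begin{cases}
\dfrac{c_l\,R^{k-1}\,\overline R^{\,l}}{\pi i}\,Q_{k-1}(t_q)\,\overline{P_l(t_q)}&\text{if $q_1$ is hyperbolic},\\[3mm]
r_{k,l}\,\delta_2^{2k-1}\,\overline{[q,q_2]}^{\,l}\,[q,q_2]^{-k}&\text{if $q_1$ is parabolic},
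\end{cases}
\]
where $r_{k,l}:=(-1)^l2^{1-k-l}\int_{-1}^1(1-u^2)^{k-1}du\in\Q^*$.

\begin{lem}\label{lemterm}
Let $q\in\Gamma q_1$ be not a multiple of $q_2$. Let $\tau$ be a path in $\PP^1(\C)$ from $\alpha$ to $\beta$ which avoids the roots of $q$. Then
\[
\nu\int_\tau\langle\Phi_q,v_{q_2}\rangle\in J(q)+\Z\,\langle v_q,v_{q_2}\rangle.
\]
If $\ax_q$ does not meet $\ax_{q_2}$ and $\tau$ is homotopic to $\pi_q(\ax_{q_2})$, then the left-hand side equals $J(q)$.
\end{lem}

\begin{proof}
All the quantities are invariant under $G$. So we may assume that $q=\delta_1X$ in the hyperbolic case. In the parabolic case we may assume that $q$ is constant, and we put $R:=0$. Then $q_2=AX^2+BX+C$ with $A\neq0$. The segment from $\alpha$ to $\beta$ is parametrized by $z=(-B+\delta_2u)/2A$, where $u$ runs from $1$ to $-1$. In both cases
\[
q_2(z)=-\frac{\delta_2^2(1-u^2)}{4A},\qquad q(z)=-\frac{[q,q_2]-Ru}{2A},\qquad dz=\frac{\delta_2}{2A}\,du.
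\]
The axis $\ax_{q_2}$ is the semicircle above this segment.

Suppose first that the two axes are disjoint. Then $q$ has no root on the segment. By \eqref{projections}, the segment is homotopic to $\pi_q(\ax_{q_2})$ in the complement of the roots of $q$. Along it we have
\begin{equation}\label{segment}
\int_\alpha^\beta\frac{q_2(z)^{k-1}}{q(z)^k}\,dz=2^{1-k}\delta_2^{2k-1}\int_{-1}^1\frac{(1-u^2)^{k-1}}{([q,q_2]-Ru)^k}\,du.
\end{equation}
In the hyperbolic case this equals $2\delta_1^{1-2k}R^{k-1}Q_{k-1}(t_q)$ by \eqref{defQ}. Together with \eqref{scalarform} and \eqref{legendre}, this gives the value $J(q)$ in both cases.

In the parabolic case all paths $\tau$ are homotopic, and we are done. In the hyperbolic case, the residue computed in Lemma \ref{lemomega} shows that a change of path adds an integral multiple of $\binom m{k-1}\langle v_q,v_{q_2}\rangle$. It remains to consider intersecting axes, for which $t_q\in(-1,1)$. We let the segment make a small detour on either side of the root $0$. The same computation then yields the two boundary values of $Q_{k-1}$ at $t_q$. The two results have mean $J(q)$, and they differ by $\pm\binom m{k-1}\langle v_q,v_{q_2}\rangle$. Since $\binom m{k-1}$ is even, the lemma follows.
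\end{proof}

Let $\gamma_2$ be the generator of $\Gamma_{q_2}$ which translates from $\alpha$ towards $\beta$, and let $\lambda$ be its complex length. Let $N$ be the open tube of radius one around $\ax_{q_2}$. The set $N\cap U$ is connected and invariant under $\gamma_2$. We choose a piecewise smooth path $\sigma_0$ in $N\cap U$ from a point $x_0$ to $\gamma_2x_0$.

\begin{prop}\label{propunfold}
The series $\sum_{q\in S(q_1,q_2)}J(q)$ converges absolutely. Modulo the subgroup of $F$ generated by the numbers $\langle v_q,v_{q_2}\rangle$, $q\in\Gamma q_1$, one has
\[
\int_{\sigma_0}\langle\Theta_{q_1},v_{q_2}\rangle\equiv
\begin{cases}c_l\lk(q_1,q_2)&\text{if $q_1$ is hyperbolic},\\
r_{k,l}\,\delta_2^{2k-1}Z_{k,l}(q_1,q_2)&\text{if $q_1$ is parabolic}.\end{cases}
\]
\end{prop}

\begin{proof}
The fixed space in $V_2$ of a non-trivial element of $G$ is a line. Hence $\Gamma_{q_2}$ acts freely on the forms in $\Gamma q_1$ which are not multiples of $q_2$. Let $\sigma:=\bigcup_{n\in\Z}\gamma_2^n\sigma_0$. Since $\gamma_2$ fixes $v_{q_2}$, the contribution of these forms unfolds to
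\[
\sum_{q\in S(q_1,q_2)}\nu\int_\sigma\langle\omega_q,v_{q_2}\rangle=\sum_{q\in S(q_1,q_2)}\nu\int_{\pi_q\circ\sigma}\langle\Phi_q,v_{q_2}\rangle.
\]
By Lemma \ref{lemconv} the sum and the integrals converge absolutely. The closure of $N$ meets the sphere at infinity only in $\alpha$ and $\beta$, where $\pi_q$ is continuous. Thus $\pi_q\circ\sigma$ is a path from $\alpha$ to $\beta$, and Lemma \ref{lemterm} applies to it.

The axes are locally finite and $\Gamma_{q_2}$ acts cocompactly on the closed tube. So for all but finitely many $q\in S(q_1,q_2)$ the axis $\ax_q$ is disjoint from $N$. For these $q$, the retraction of $N$ onto $\ax_{q_2}$ gives a homotopy from $\pi_q\circ\sigma$ to $\pi_q(\ax_{q_2})$, and the corresponding term equals $J(q)$. The remaining terms are congruent to $J(q)$. This proves the convergence. It also proves the formula if $\Gamma q_1$ contains no multiple of $q_2$.

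Suppose that $q=\mu q_2$ lies in $\Gamma q_1$. Then $t_q=\mu\delta_2/\delta_1=\pm1$. In a coordinate in which $q_2=\delta_2X$, the element $\gamma_2$ acts by $z\mapsto e^\lambda z$. By \eqref{scalarform} and \eqref{legendre},
\[
\nu\langle\Phi_q,v_{q_2}\rangle=\frac{\delta_1^{2k-1}}{2\pi i}\,c_l\,\overline R^{\,l}\,t_q^l\,\frac{dz}{\mu^k\delta_2z}=\frac{c_l\,R^{k-1}\,\overline R^{\,l}}{2\pi i}\,\varepsilon\,\frac{dz}z.
\]
The integral of $dz/z$ over $\pi_q\circ\sigma_0$ is a determination of $\lambda$. By Lemma \ref{lemomega} (ii), another determination changes the result by an integral multiple of $\langle v_q,v_{q_2}\rangle$. This accounts for the term $\varepsilon\lambda$ in \eqref{deflk}.
\end{proof}

\subsection{Periods over a cusp torus}

Now let $q_1$ be parabolic and suppose that $\infty$ is a cusp. We use the notation of \eqref{torusforms}. For $q=AX^2+BX+C$ one has $[q,1]=-2A$.

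\begin{prop}\label{proptorus}
The series $Z_{k,l}(q_1,1)$ converges absolutely, and
\[
\int_{T_y}\langle\Theta_{q_1}\wedge\omega_1\rangle=-\frac{2\pi i}{m+1}\,(-2)^{k-l}\,Z_{k,l}(q_1,1).
\]
\end{prop}

\begin{proof}
A constant form $q$ contributes nothing, since $dz\wedge dz=0$. The lattice $\Lambda$ acts freely on the other forms in $\Gamma q_1$. By Lemma \ref{lemconv} the integral unfolds to the absolutely convergent sum
\[
\sum_{q\in S(q_1,1)}\int_{\C\times\{y\}}\langle\omega_q\wedge\omega_1\rangle.
\]
To compute a term we translate, so that $q=AX^2$. Put $w:=\pi_q(z,y)=z+y^2/\bar z$. On the horosphere, \eqref{reproduce} gives
\[
\langle\omega_q\wedge\omega_1\rangle=\frac{\bar A^l}{A^k}\,\frac{(w-z)^m}{w^{m+2}}\,dw\wedge dz=\frac{\bar A^l}{A^k}\,\frac{y^{2m+2}}{(|z|^2+y^2)^{m+2}}\,dz\wedge d\bar z.
\]
The integral of this form over $\C$ is $-2\pi i\,\bar A^lA^{-k}/(m+1)$.
\end{proof}

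\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}

Assume first that $\Gamma$ is torsion-free. If $q_2$ is hyperbolic, then $v_{q_2}\in V(F)$ is fixed by $\gamma_2$. By Proposition \ref{proprational} the integral in Proposition \ref{propunfold} lies in $F$. For hyperbolic $q_1$ we obtain $\lk(q_1,q_2)\in F$. This is Theorem \ref{thmA} (i) when $\varepsilon=0$. In the situation of (ii) one has $\varepsilon=1$ and $R=\Delta(q_1)\in F^*$, and (ii) follows. For parabolic $q_1$ we obtain Theorem \ref{thmB} (i), because $\delta_2^2\in F^*$.

If both forms are parabolic, we conjugate by an element of $\PSL_2(F)$ and multiply $q_2$ by an element of $F^*$, so that $q_2=1$. By Proposition \ref{proprational} the class of $\Theta_{q_1}$ lies in $H^1(\Gamma,V(F))$. The class of $\omega_1$ lies in $H^1(\Lambda,V(F))$. Hence their cup product over $T_y$ lies in $F$, and Proposition \ref{proptorus} gives Theorem \ref{thmB} (ii).

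Finally, let $\Gamma$ be arbitrary, and let $\Gamma'$ be a torsion-free subgroup of finite index. The orbit $\Gamma q_1$ is a finite union of $\Gamma'$-orbits, each consisting of forms which are special for $\Gamma'$. The group $\Gamma_{q_2}$ acts freely on the forms which are not multiples of $q_2$. Thus each of the series \eqref{defG} and \eqref{defZ} for $\Gamma$ is a finite sum of series of the same kind for $\Gamma'$, with the same $\delta_i$, divided by $[\Gamma_{q_2}:\Gamma'_{q_2}]$. This completes the proofs. \qed

\section{Denominators and torsion in homology}\label{sectors}

In this section we work under the hypotheses of Theorem \ref{thmC}. Thus $M$ is closed and $V=V_m$. Let $L:=V_m(\Op)$. Since $p>m$, the binomial coefficients $\binom mr$ are units in $\Op$, and $L$ is self-dual for $\langle\cdot,\cdot\rangle$. By Lemma \ref{lemvanish} and Poincar\'e duality, $H^1(\Gamma,V)$ and $H^2(\Gamma,V)$ vanish. In particular $H=H_1(\Gamma,L)$ is finite.

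We shall use the following theorem of Guralnick \cite[Theorem A]{Gu}. If a finite group has no non-trivial normal $p$-subgroup, then each of its faithful representations of dimension at most $p-2$ in characteristic $p$ is completely reducible.

\begin{lem}\label{lemgenerate}
The classes $z_q$, for $q$ hyperbolic over $\Op$, generate $H$.
\end{lem}

\begin{proof}
By Nakayama's lemma it suffices to show that a linear functional on $H/\pp H$ which vanishes on all the $z_q$ is zero. The space $H/\pp H$ embeds in $H_1(\Gamma,V_m(\kk))$. So the functional is given by a cocycle $\xi:\Gamma\to V_m(\kk)$, and we shall show that $\xi$ is a coboundary.

For $\gamma=\pm\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$ let $q_\gamma:=cX^2+(d-a)X-b$, which is defined up to sign. If $\gamma\neq1$, this is a hyperbolic form over $\Op$, and $\gamma$ is a power of a generator of its stabilizer. Our assumption therefore gives
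\[
\langle\xi(\gamma),q_\gamma^{k-1}\rangle=0\quad\text{in $\kk$, for all }\gamma\in\Gamma.
\]
Let $\Gamma(\pp)$ be the kernel of $\Gamma\to\PSL_2(\kk)$. For $h\in\Gamma(\pp)$ one has $\xi(h\gamma)=\xi(h)+\xi(\gamma)$ and $q_{h\gamma}\equiv\pm q_\gamma$ modulo $\pp$. Hence $\xi(h)$ is orthogonal to all the $q_\gamma^{k-1}$. The reductions of these vectors span a $\Gamma$-invariant subspace of $V_m(\kk)$. It is non-zero because $\Gamma\neq\Gamma(\pp)$, so by irreducibility it is the whole space. Thus $\xi$ vanishes on $\Gamma(\pp)$, and it is a cocycle of the finite group $\Gamma/\Gamma(\pp)$.

This group acts faithfully on $V_m(\kk)$, as one sees from \eqref{action}. It also acts irreducibly, and so it has no non-trivial normal $p$-subgroup. The extension of $\kk$ by $V_m(\kk)$ defined by $\xi$ has dimension $2k\leq p-2$. It splits by Guralnick's theorem, which means that $\xi$ is a coboundary.
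\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Poincar\'e duality, the inverse of the connecting map for $0\to L\to V\to V/L\to0$, and evaluation give isomorphisms of $\Op$-modules
\begin{equation}\label{linking}
H\cong H^2(\Gamma,L)\cong H^1(\Gamma,V/L)\cong\Hom_{\Op}(H,\C/\Op)=\Hom_{\Op}(H,F/\Op).
\end{equation}
For the third one we use that $V/L=\Hom_{\Op}(L,\C/\Op)$ and that $\C/\Op$ is an injective $\Op$-module. The last equality holds because $H$ is finite. Thus \eqref{linking} defines a perfect pairing on $H$, the linking form.

Let $q_1$ be hyperbolic over $\Op$ and let $x_0\in U$. For each $\gamma\in\Gamma$ choose a path $\sigma_\gamma$ in $U$ from $x_0$ to $\gamma x_0$. By \eqref{loops}, the map $\gamma\mapsto\int_{\sigma_\gamma}\Theta_{q_1}$ reduces to a cocycle $\theta$ with values in $V/L$. Its image in $H^2(\Gamma,L)$ is represented by the cocycle which sends $(\gamma,\gamma')$ to the integral of $\Theta_{q_1}$ over the loop $\sigma_\gamma+\gamma\sigma_{\gamma'}-\sigma_{\gamma\gamma'}$. The winding number of this loop around an axis is the intersection number of the axis with a disc bounded by the loop. By \eqref{loops}, the integral is therefore $(-1)^{k-1}\binom m{k-1}$ times the intersection of the disc with the cycle
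\[
\sum_{q\in\Gamma q_1}\ax_q\otimes q^{k-1}.
\]
This cycle is the lift of $z_{q_1}$ to $\HH^3$. Hence $\theta$ corresponds under \eqref{linking} to $\pm\binom m{k-1}z_{q_1}$, with a sign which does not depend on $q_1$.

Let $q_2$ be a second hyperbolic form over $\Op$. All the numbers $\langle v_q,v_{q_2}\rangle$ in Proposition \ref{propunfold} lie in $\Op$, and $c_0=1$. So the value of $\theta$ on $z_{q_2}$ is $\lk(q_1,q_2)$ modulo $\Op$. It follows that the linking form, multiplied by the unit $\pm\binom m{k-1}$, takes the values stated in the theorem. Together with Lemma \ref{lemgenerate} this proves the first assertion. Since the pairing is perfect and the $z_q$ generate $H$, a power of $\pp$ annihilates $H$ if and only if it annihilates all the $\lk(q_1,q_2)$ in $F/\Op$. This proves the second.
\end{proof}

\end{document}
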